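\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathds{1}}
\newcommand{\ii}{\infty}
\newcommand{\gB}{\mathfrak{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\allowdisplaybreaks[1]

\title[Landau damping of non-decaying perturbations]{Landau damping of non-decaying perturbations in the Hartree equation for infinitely many particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

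\begin{document}

\begin{abstract}
We study the nonlinear Hartree equation near a linearly stable homogeneous gas, for perturbations which do not decay at infinity. In every dimension and for every bounded interaction symbol, we prove that a small perturbation is damped if it is analytic in the velocity and if its spatial frequencies are distributed according to a finite measure. The density becomes uniformly constant and the state converges weakly to a homogeneous one. This covers quasi-periodic and almost periodic data, with no condition on the small divisors, and the estimates are uniform in the Planck constant. For periodic and for Diophantine quasi-periodic data, we show that finite regularity is enough. In the periodic case the Coulomb potential and the Fermi sea at zero temperature are allowed.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
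\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The subject of this article is the long-time behavior of the Hartree equation
\begin{equation}\label{eq:Hartree}
\left\{\begin{array}{rcl}
i\hbar\,\partial_t\gamma&=&\big[-\tfrac{\hbar^2}{2}\Delta+w*\rho_\gamma,\gamma\big],\\[2pt]
\gamma(0)&=&\gamma_0,
\end{array}\right.
\end{equation}
for a gas which fills the whole of $\R^d$, $d\ge1$. The unknown $\gamma(t)$ is a bounded self-adjoint operator on $L^2(\R^d)$, the function $\rho_\gamma(x)=(2\pi\hbar)^d\gamma(x,x)$ is its density, and $w$ is the interaction.

A Fourier multiplier $\gamma_g:=g(-i\hbar\nabla)$ with $g\in L^1\cap L^\ii$ has a constant density and is therefore a stationary solution. The main examples are the

\smallskip
\noindent$\bullet$ \emph{Fermi, Bose and Boltzmann gases at temperature $T>0$}:
\begin{equation}\label{eq:thermal}
g(v)=\frac{1}{e^{(|v|^2/2-E)/T}+\varsigma},\qquad \varsigma=1,\,-1,\,0,
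\end{equation}
where $E<0$ if $\varsigma=-1$;

\smallskip
\noindent$\bullet$ \emph{Fermi sea}:
\begin{equation}\label{eq:sea}
g(v)=\1(|v|\le v_{\rm F}).
\end{equation}

The question whether such a gas relaxes after it has been perturbed was raised by Lewin and Sabin~\cite{LS1,LS2}. In~\cite{LS2} they proved that $\gamma(t)\rightharpoonup\gamma_g$ in dimension two, when $\gamma_0-\gamma_g$ is small in a Schatten space. Higher dimensions, singular interactions and rougher $g$ were treated by Chen, Hong and Pavlovi\'c~\cite{CHP}, Collot and de Suzzoni~\cite{CdS1,CdS2}, Hadama~\cite{Had}, and Borie, Hadama and Sabin~\cite{BHS}. In dimensions $d\ge3$, You~\cite{You} obtained decay rates and Smith~\cite{Sm1,Sm2} obtained estimates which are uniform in $\hbar$. See also~\cite{NY} for the exchange term and~\cite{BGLN} for the linearized Coulomb problem.

In all these works the perturbation vanishes at infinity. It spreads over a larger and larger volume, and what is left behind is the original gas. This mechanism says nothing about a gas which has been disturbed \emph{everywhere}, for instance by a short pulse of one or several optical lattices. The perturbation then carries a positive energy per unit volume, which has nowhere to go. Its Schatten norms and its relative entropy are infinite. If the gas relaxes, this must be due to phase mixing alone, and the limit will in general not be $\gamma_g$.

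For the Vlasov equation, which is the classical counterpart of~\eqref{eq:Hartree}, relaxation by phase mixing is called Landau damping. It was proved for analytic \emph{periodic} data by Mouhot and Villani~\cite{MV}, and then for Gevrey data in~\cite{BMM1,GNR,IPWW}. In Sobolev spaces, plasma echoes are an obstruction~\cite{Bed}. Localized data with screened interactions are treated in~\cite{BMM2,HNR}, and large periodic boxes in~\cite{HL}. The periodic theory uses that the non-zero frequencies stay away from the origin, and the localized theory uses that the small frequencies occupy a small volume. Both properties are lost as soon as two incommensurate waves are superposed. A wave of frequency $k$ is damped on the time scale $1/|k|$, the nonlinearity creates all the integer combinations of the initial frequencies, and these accumulate at $0$. We are not aware of a previous nonlinear damping result in this situation, for either equation.

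We prove here that the small divisors do not prevent the damping. If $\gamma_0-\gamma_g$ is small and analytic in the velocity, and if its spatial frequencies are distributed according to an \emph{arbitrary} finite measure, then
$$\rho_{\gamma(t)}\longrightarrow\rho_\ii\quad\text{uniformly on }\R^d,\qquad\gamma(t)\rightharpoonup g_\ii(-i\hbar\nabla),$$
for a constant $\rho_\ii$ and a new distribution $g_\ii$. This holds in every dimension, for every bounded $\hat w$ satisfying the linear stability condition, and uniformly in $\hbar$. Our second result is specific to quantum mechanics. At fixed $\hbar$, and for periodic or Diophantine frequencies, analyticity can be replaced by a finite number of derivatives.

The results are stated and discussed in Section~\ref{sec:results}. Section~\ref{sec:linear} deals with the linear response. Section~\ref{sec:higher} contains the central estimate, which controls all the orders of perturbation theory at once. We deduce the main theorem in Section~\ref{sec:proof} and treat finite regularity in Section~\ref{sec:finite}.

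%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}\label{sec:results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We describe an operator $\gamma$ by the function
$$F_\gamma(x,\eta):=(2\pi\hbar)^d\,\gamma\big(x-\hbar\eta/2,\,x+\hbar\eta/2\big),$$
which is the Fourier transform of its Wigner function in the velocity. Thus $\rho_\gamma=F_\gamma(\cdot,0)$ and $F_{\gamma_g}=\hat g(\eta):=\int e^{-i\eta\cdot v}g(v)\,dv$. When $F_\gamma=e^{ik\cdot x}\phi(\eta)$, the operator $\gamma$ is a Fourier multiplier between two factors $e^{ik\cdot x/2}$, and $\|\gamma\|\le\|\phi\|_{L^1}$.

Let $\gB$ be the Banach algebra of the functions $u(x)=\int e^{ik\cdot x}\,\hat u(dk)$, where $\hat u$ is a finite complex measure. The norm $\|u\|_\gB\ge\|u\|_{L^\ii}$ is the total variation of $\hat u$. The interaction is specified by a real and even Borel function $\hat w$ with
$$|\hat w(k)|\le W,$$
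and $w*u$ is the element of $\gB$ associated with the measure $\hat w\,\hat u$. Integrable potentials and delta potentials are included. A constant potential has no effect in~\eqref{eq:Hartree}, so we redefine $\hat w$ at the single point $k=0$ by $\hat w(0)=0$.

By a \emph{solution} of~\eqref{eq:Hartree} we mean a family $\gamma(t)=U_V(t)\gamma_0U_V(t)^*$, where $U_V$ is the propagator of $-\hbar^2\Delta/2+V(t)$ and where $V\in C^0(\R_+,\gB)$ is real and equal to $w*\rho_\gamma$. Negative times are similar.

We set
$$s(a):=\frac2\hbar\sin\frac{\hbar a}{2},\qquad\text{so that}\qquad|s(a)|\le\min\big(|a|,2/\hbar\big),$$
with $s(a):=a$ for $\hbar=0$. Linear stability is expressed by the usual Penrose condition
\begin{equation}\label{eq:Penrose}
\left|1+\hat w(k)\int_0^\ii e^{-zt}s(t|k|^2)\,\hat g(tk)\,dt\right|\ge\theta>0,\qquad k\ne0,\quad\Re z\ge0.
\end{equation}
For the gases~\eqref{eq:thermal} it holds, uniformly in $\hbar$, for every bounded $\hat w\ge0$ (Proposition~\ref{prop:Penrose} below). It also holds when $W$ is small.

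We consider initial data $\gamma_0=\gamma_g+Q_0$, where $Q_0$ is self-adjoint and
\begin{equation}\label{eq:data}
F_{Q_0}(x,\eta)=\int_{\R^d}e^{ik\cdot x}\phi_k(\eta)\,\mu(dk),\qquad|\phi_k(\eta)|\le e^{-\lambda_0|\eta|}.
\end{equation}
Here $\mu$ is a finite non-negative measure, and $\phi_k(\eta)$ is Borel in $k$ and continuous in $\eta$.

\begin{theorem}[Landau damping for arbitrary frequencies]\label{thm:main}
Let $d\ge1$ and $\lambda_0,W,\theta>0$. Let $g\in L^1(\R^d,\R)$ be such that $|\hat g(\eta)|\le C_ge^{-\lambda_0|\eta|}$. There exist $\lambda,B>0$, depending only on $g,\lambda_0,W,\theta$, with the following property.

Assume that $\hbar>0$ and $\hat w$ satisfy~\eqref{eq:Penrose}, and that $Q_0$ satisfies~\eqref{eq:data} with $\mu(\R^d)\le1/(2B)$. Define the finite measure
\begin{equation}\label{eq:nu}
\nu:=\sum_{n\ge1}B^n\mu^{*n}.
\end{equation}
Then~\eqref{eq:Hartree} has a unique global solution. For all $t\ge0$ and $\eta\in\R^d$, the function $F_{\gamma(t)}(\cdot,\eta)-\hat g(\eta)$ belongs to $\gB$, and its measure is dominated by
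\begin{equation}\label{eq:majorant}
\boxed{\;e^{-2\lambda|\eta+tk|+\lambda|\eta|}\,\nu(dk).\;}
\end{equation}
Furthermore, there is a function $g_\ii$ with $|\hat g_\ii(\eta)-\hat g(\eta)|\le\nu(\{0\})e^{-\lambda|\eta|}$ such that
\begin{equation}\label{eq:limit}
\lim_{t\to\ii}\ \sup_{x\in\R^d,\ |\eta|\le L}\big|F_{\gamma(t)}(x,\eta)-\hat g_\ii(\eta)\big|=0\qquad\text{for all }L>0.
\end{equation}
In particular $\gamma(t)\rightharpoonup g_\ii(-i\hbar\nabla)$. With $\rho_\ii:=\hat g_\ii(0)$, we have
\begin{equation}\label{eq:density}
\|\rho_{\gamma(t)}-\rho_\ii\|_{L^\ii}\le\int_{k\ne0}e^{-2\lambda t|k|}\,\nu(dk)\underset{t\to\ii}{\longrightarrow}0
\end{equation}
and $\int_0^\ii\|\nabla V(t)\|_{L^\ii}\,dt\le WB\lambda^{-1}\mu(\R^d)$.
\end{theorem}

Let us comment on the assumptions. The exponential bounds mean analyticity in the velocity, which holds for the gases~\eqref{eq:thermal}. Neither decay nor differentiability in $x$ is required. An atomic $\mu$ gives periodic, quasi-periodic and almost periodic perturbations. An absolutely continuous $\mu$ gives localized ones, and a measure carried by a subspace describes a line or a plane of defects. All these may be superposed.

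A physical example is the state $\gamma_0=e^{iu/\hbar}\gamma_ge^{-iu/\hbar}$ produced by a pulse $u(x)=\sum_ju_je^{ik_j\cdot x}$, with $u$ real and $\sum_j|u_j|<\ii$. Here
$$F_{\gamma_0}=\hat g(\eta)\exp\Big(\sum_ju_j\,s(k_j\cdot\eta)\,e^{ik_j\cdot x}\Big).$$
Expanding the exponential shows that the theorem applies, with $\lambda_0/2$ in place of $\lambda_0$, as soon as $\sum_j|k_j||u_j|$ is small. The $k_j$ are arbitrary.

If $\mu$ has no atom, then $\nu(\{0\})=0$ and the gas returns to $\gamma_g$. In general the limit is not even the spatial average of $\gamma_0$. For instance, if $g=0$ and $F_{Q_0}=2\delta\cos(k\cdot x)\phi(\eta)$ with $\phi$ a centered Gaussian, our proof gives
$$\hat g_\ii(\eta)=\delta^2\,\hat w(k)s(k\cdot\eta)\int_0^\ii\phi(tk)\big(\phi(\eta+tk)-\phi(\eta-tk)\big)\,dt+O(\delta^3).$$

The convergence in~\eqref{eq:density} can be arbitrarily slow, already for $w=0$. Rates are read off from $\mu$. We say that $\Gamma=\{n_1\omega_1+\dots+n_J\omega_J:n\in\Z^J\}\subset\R^d$ is \emph{Diophantine} with exponent $\beta\ge1$ if
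\begin{equation}\label{eq:Dioph}
|k|\ge c\,|k|_\Gamma^{-\beta}\qquad\text{for all }k\in\Gamma\setminus\{0\},
\end{equation}
where $|k|_\Gamma$ is the smallest value of $\sum_j|n_j|$ among the representations of $k$.

\begin{corollary}[Rates and scattering]\label{cor:rates}
In Theorem~\ref{thm:main}, the norm $\|\rho_{\gamma(t)}-\rho_\ii\|_{L^\ii}$ is
\begin{itemize}
\item[(i)] $O(e^{-ct})$ if $\mu$ is carried by a lattice;
\item[(ii)] $O(\exp(-ct^{1/(1+\beta)}))$ if $\mu$ is carried by a Diophantine group and $\int e^{\delta|k|_\Gamma}\mu(dk)\le1/(2B)$ for some $\delta>0$;
\item[(iii)] $O(t^{-\alpha})$ if every ball of radius $r$ has $\mu$-measure at most $Cr^\alpha$.
\end{itemize}
In the cases {\rm(i)}, {\rm(ii)}, and {\rm(iii)} with $\alpha>1$, the solution scatters: the operator $e^{-i\hbar t\Delta/2}\gamma(t)e^{i\hbar t\Delta/2}$ converges in norm as $t\to\ii$.
\end{corollary}

Case (iii) gives the free rate $t^{-d}$ for well localized data, and the rate $t^{-m}$ for a defect of codimension $m$. For localized data we ask for more regularity than the works quoted in the introduction, but the dimensions one and two are included.

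\begin{corollary}[Semi-classical limit]\label{cor:classical}
Assume that~\eqref{eq:Penrose} holds for all $\hbar\in(0,1]$ with the same $\theta$, and that $F_{Q_0}$ does not depend on $\hbar$. As $\hbar\to0$, the function $F_{\gamma(t)}(x,\eta)$ converges uniformly for $t\ge0$, $x\in\R^d$ and $|\eta|\le L$. The limit $F$ satisfies~\eqref{eq:majorant}--\eqref{eq:density}, and it solves the Vlasov equation
$$\partial_tF+i\nabla_x\cdot\nabla_\eta F=i(\eta\cdot\nabla V)F,\qquad V=w*F(t,\cdot,0),$$
in the sense of distributions for $t>0$.
\end{corollary}

We now fix $\hbar=1$ and drop analyticity. Let $\Gamma$ be a subgroup of $\R^d$, of one of the following two types:
\begin{itemize}
\item[(a)] $\Gamma$ is a lattice. We then set $|k|_\Gamma:=0$ and $\sigma:=0$, and take any $q>1$.
\item[(b)] $\Gamma$ is Diophantine. We then take any $\sigma\ge2\beta$ and set $q:=\sigma+3$.
\end{itemize}
For $F_Q=\sum_{k\in\Gamma}e^{ik\cdot x}\phi_k(\eta)$, with $\phi_k$ continuous, we define
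$$\|Q\|_{\Gamma,q}:=\sum_{k\in\Gamma}\sup_\eta\,(1+|k|_\Gamma+|\eta|)^q|\phi_k(\eta)|.$$

\begin{theorem}[Landau damping in finite regularity]\label{thm:finite}
Let $\hbar=1$ and let $g\in L^1\cap L^\ii$ be real, with $\|\gamma_g\|_{\Gamma,q}<\ii$. Assume that~\eqref{eq:Penrose} holds for $k\in\Gamma\setminus\{0\}$. There exist $\epsilon_0,C>0$ such that, for every bounded self-adjoint $Q_0$ with $\|Q_0\|_{\Gamma,q}\le\epsilon_0$, the equation~\eqref{eq:Hartree} has a unique global solution, and
\begin{equation}\label{eq:finite}
\sum_{k\in\Gamma}\int_0^\ii|k|\,(1+|k|_\Gamma+t|k|)^\sigma\,|\hat V(t,\{k\})|\,dt\le C\|Q_0\|_{\Gamma,q}.
\end{equation}
The solution scatters in the operator norm, and~\eqref{eq:limit} holds for some bounded $g_\ii$.
\end{theorem}

In both theorems, only the values of $\hat w$ on the group generated by the frequencies play a role. For periodic data we may therefore take the Coulomb interaction $\hat w(k)=|k|^{-2}$, set to zero outside of $\Gamma\setminus\{0\}$. Theorem~\ref{thm:finite} then gives Landau damping for the quantum electron gas in finite regularity, in contrast with the classical situation~\cite{Bed}.

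Case (a) also covers the Fermi sea~\eqref{eq:sea} for $d\ge2$, since $\hat g(\eta)=O(|\eta|^{-(d+1)/2})$. The integral in~\eqref{eq:Penrose} is then $O(1/|k|)$. Hence the Penrose condition holds if $|\hat w(k)|\le c_g|k|$ on $\Gamma\setminus\{0\}$, that is, for short periods or weak coupling of either sign.

Several problems are left open. We say nothing about long waves in a repulsive Fermi sea, for which~\eqref{eq:Penrose} fails~\cite{LS2}, nor about non-periodic Coulomb systems or large data. Stationary random fields with a continuous spectrum do not belong to $\gB$. Finally, we do not decide whether analyticity is necessary in Theorem~\ref{thm:main}.

\medskip

Here is the strategy of the proof of Theorem~\ref{thm:main}. As in~\cite{LS2}, we expand the propagator in powers of $V$, invert the linear response and estimate the other terms. The term of order $m$ is an integral over polygonal paths $\xi(t)$ in the variable $\eta$. At each of its $m$ corners, the path pays a factor $|\ell|\,|\xi(t)|\,|\hat V(t,\ell)|$. The factors $|\xi(t)|$ are unbounded, and they are responsible for the echoes.

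We measure $V(t)$ in a complex strip of width $\Lambda(t)$, and we let the solution choose this width through the differential equation
\begin{equation}\label{eq:idea}
\Lambda''(t)=-M\,a(t),\qquad a(t)=\int|\ell|\,e^{\Lambda(t)|\ell|}\,|\hat V(t,d\ell)|,
\end{equation}
where $M$ is a large constant. An elementary inequality (Lemma~\ref{lem:path}) shows that the concavity of $\Lambda$ yields a gain $\exp(-M\int a|\xi|)$ on every path. Up to harmless errors, this is the survival probability of a process which jumps at the rate $Ma(t)|\xi(t)|$. The term of order $m$ is thus $M^{-m}$ times a probability, whatever the frequencies are. Echoes never have to be located, and no small divisor appears.

Strips whose width grows almost linearly in time come from~\cite{MV}, see also~\cite{GNR}. Letting the solution determine its radius of analyticity is an idea of Chemin~\cite{Che}. Spaces like $\gB$, and probabilistic readings of Duhamel expansions, were used for the Navier--Stokes equation in~\cite{GIMM} and~\cite{LJS}, respectively. What is specific to our argument is the second order equation~\eqref{eq:idea} and its use in Lemmas~\ref{lem:path} and~\ref{lem:jump}.

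%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Linear response theory}\label{sec:linear}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Expansion of the solution}

If $F_\gamma=e^{ik\cdot x}\phi(\eta)$, a direct computation gives
\begin{equation}\label{eq:rules}
\begin{aligned}
F_{e^{i\hbar t\Delta/2}\gamma e^{-i\hbar t\Delta/2}}&=e^{ik\cdot x}\phi(\eta+tk),\\
F_{(i\hbar)^{-1}[e^{i\ell\cdot x},\gamma]}&=-e^{i(k+\ell)\cdot x}s(\ell\cdot\eta)\phi(\eta).
\end{aligned}
\end{equation}
Let $\hbar>0$ and $V\in L^1_{\rm loc}(\R_+,\gB)$, possibly complex-valued. Let $\gamma^V$ be the solution of the linear equation $i\hbar\partial_t\gamma=[-\hbar^2\Delta/2+V,\gamma]$ with initial datum $\gamma_0$. We write $\hat F_0(dk,\eta)=\hat g(\eta)\delta_0(dk)+\phi_k(\eta)\mu(dk)$; in Theorem~\ref{thm:finite}, $\mu$ is the counting measure of $\Gamma$. The Dyson series of $\gamma^V$ and~\eqref{eq:rules} give
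\begin{multline}\label{eq:Dyson}
F_{\gamma^V(\tau)}(x,\eta)=\sum_{m\ge0}(-1)^m\int_{0<t_1<\dots<t_m<\tau}\int e^{ik\cdot x}\,\hat F_0\big(dk_0,\xi(0)\big)\times\\
\times\prod_{i=1}^ms\big(\ell_i\cdot\xi(t_i)\big)\,\hat V(t_i,d\ell_i)\,dt_i,
\end{multline}
where $k=k_0+\ell_1+\dots+\ell_m$ and
\begin{equation}\label{eq:path}
X(t)=tk_0+\sum_{t_i<t}(t-t_i)\ell_i,\qquad\xi(t)=\eta+X(\tau)-X(t).
\end{equation}
We will repeatedly use that
\begin{equation}\label{eq:xi0}
\xi(t)=\xi(0)-X(t),\qquad\eta+\tau k=\xi(0)+\sum_it_i\ell_i.
\end{equation}
Since $\xi''=-\sum_i\ell_i\delta_{t_i}$ and $\xi(\tau)=\eta$, we also have
\begin{equation}\label{eq:Green}
\xi(t)=\Big(1-\frac t\tau\Big)\xi(0)+\frac t\tau\,\eta+\sum_iG(t,t_i)\ell_i,
\end{equation}
where $G(t,t')=\min(t,t')-tt'/\tau\in[0,t']$ is the Green function of $[0,\tau]$.

The series~\eqref{eq:Dyson} converges absolutely because $|s|\le2/\hbar$. It also gives
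$$\|\rho_{\gamma^V(\tau)}-\rho_{\gamma^{V'}(\tau)}\|_\gB\le C\int_0^\tau\|V(t)-V'(t)\|_\gB\,dt$$
on bounded time intervals and for $V,V'$ in bounded sets. By Gr\"onwall's lemma, the equation
\begin{equation}\label{eq:fixed}
V=w*\rho_{\gamma^V}
\end{equation}
has at most one solution in $C^0(\R_+,\gB)$. Taking adjoints shows that $\overline V$ is a solution whenever $V$ is, so the solution is real. For both theorems it is thus enough to construct a complex-valued solution of~\eqref{eq:fixed}.

\subsection{Inversion of the linear response}

Take $\eta=0$ in~\eqref{eq:Dyson}, and consider the term with $m=1$ which comes from $\hat g\,\delta_0$. When $V=w*\rho$, its component of frequency $k$ is minus the time convolution of $\hat\rho$ with
$$K_k(t):=\hat w(k)\,s(t|k|^2)\,\hat g(tk),\qquad t\ge0.$$
We define the resolvent $r_k$ by $(\delta_0+K_k)*(\delta_0-r_k)=\delta_0$.

\begin{lemma}\label{lem:resolvent}
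Under the assumptions of Theorem~\ref{thm:main}, with $\hbar=0$ allowed, there exist $\lambda\in(0,\lambda_0/6]$ and $C_0$, depending only on $g,\lambda_0,W,\theta$, such that
$$\int_0^\ii e^{3\lambda t|k|}|r_k(t)|\,dt\le C_0\qquad\text{for all }k\ne0.$$
Under those of Theorem~\ref{thm:finite}, $\int_0^\ii(1+t|k|)^\sigma|r_k(t)|\,dt\le C_0$ for all $k\in\Gamma\setminus\{0\}$.
\end{lemma}

\begin{proof}
We use Gelfand's theorem on weighted convolution algebras~\cite[Chap.~4]{GLS}. Let $\varpi(u)=e^{\alpha u}(1+u)^\sigma$ with $\alpha,\sigma\ge0$, and let $\kappa\in L^1(\R_+,\varpi)$ have the Laplace transform $\tilde\kappa$. Then $\delta_0+\kappa$ is invertible in $\C\delta_0+L^1(\R_+,\varpi)$ if and only if $1+\tilde\kappa(z)\ne0$ for $\Re z\ge-\alpha$.

We have $K_k(t)=|k|\kappa(t|k|)$, where
$$\kappa(u)=c\,\frac{\sin(bu)}{b}\,\hat g(ue),\qquad c=\hat w(k),\quad b=\frac{\hbar|k|}2,\quad e=\frac k{|k|}.$$
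Let $\mathcal K$ be the set of all such $\kappa$, with $|c|\le W$, $b\in[0,\ii]$ and $|e|=1$, for which $|1+\tilde\kappa|\ge\theta$ on $\{\Re z\ge0\}$. The value $b=\ii$ corresponds to $\kappa=0$. In case (a) of Theorem~\ref{thm:finite} we restrict $b$ to $[b_0,\ii]$, where $2b_0$ is the length of the shortest non-zero vector of $\Gamma$.

Take $\varpi=e^{3\lambda u}$ for Theorem~\ref{thm:main} and $\varpi=(1+u)^\sigma$ for Theorem~\ref{thm:finite}. Since $|\sin(bu)/b|\le\min(u,1/b)$, dominated convergence shows that $\mathcal K$ is compact in $L^1(\R_+,\varpi)$. In the first case, $\tilde\kappa'$ is uniformly bounded on $\{\Re z\ge-\lambda_0/2\}$. Hence $|1+\tilde\kappa|\ge\theta/2$ on $\{\Re z\ge-3\lambda\}$ if $\lambda$ is small enough. In all cases, $\delta_0+\kappa$ is invertible for every $\kappa\in\mathcal K$. Inversion is continuous, hence bounded on $\mathcal K$.
\end{proof}

Criteria of the following kind are known, see~\cite{LS2,You,BHS}. We give a proof because we need uniformity in $\hbar$.

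\begin{proposition}[Defocusing interactions]\label{prop:Penrose}
Let $g(v)=f(|v|^2)$ be integrable, with $f\in C^1(\R_+)$, $f'<0$ and $|\hat g(\eta)|\le C(1+|\eta|)^{-3}$. For every $W$ there is $\theta>0$ such that~\eqref{eq:Penrose} holds for all $\hbar\ge0$ and all $0\le\hat w\le W$.
\end{proposition}

\begin{proof}
The one-dimensional marginal $h$ of $g$ is even and $C^1$, and $h'(p)<0$ for $p>0$. Let $h_b(p)=(h(p-b)-h(p+b))/(2b)$ and $h_0=-h'$. The function $h_b$ is odd, integrable, and positive for $p>0$. With $b=\hbar|k|/2$, the integral in~\eqref{eq:Penrose} equals $m_b(z/|k|)$, where
$$m_b(z)=\int_0^\ii e^{-zu}\,\frac{\sin(bu)}b\,\hat h(u)\,du.$$
For $\Re z>0$ we have $m_b(z)=\int_\R p\,h_b(p)(p^2+z^2)^{-1}dp$. This is positive if $z$ is real, and non-real otherwise. On the imaginary axis, $\Im m_b(iy)=-\pi h_b(y)\ne0$ for $y\ne0$, and $m_b(0)\ge0$ by continuity. Therefore $1+c\,m_b(z)\ne0$ for $c\in[0,W]$, $b\ge0$ and $\Re z\ge0$. Since $m_b(z)$ is continuous and tends to $0$ when $b+|z|\to\ii$, the result follows by compactness.
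\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Higher order terms}\label{sec:higher}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $g$, $\hat w$ and $\hbar\ge0$ satisfy the assumptions of Theorem~\ref{thm:main}, and $\lambda$ is given by Lemma~\ref{lem:resolvent}. Constants depend only on $g,\lambda_0,W,\theta$.

\subsection{The interaction of $n$ waves}

Fix $n\ge1$, frequencies $k_1,\dots,k_n\in\R^d$, and continuous functions $\phi_1,\dots,\phi_n$ for which
$$\|\phi_j\|:=\sup_\eta e^{\lambda_0|\eta|}|\phi_j(\eta)|<\ii.$$
For $S\subset[n]:=\{1,\dots,n\}$ we write $k_S=\sum_{j\in S}k_j$. We define $F_S(t,\eta)$ to be the coefficient of $\prod_{j\in S}z_je^{ik_j\cdot x}$ in the formal solution starting from $\hat g+\sum_jz_je^{ik_j\cdot x}\phi_j$.

Precisely, let $\Phi_\emptyset=\hat g$, $\Phi_{\{j\}}=\phi_j$, and $\Phi_S=0$ for $|S|\ge2$. Then $F_\emptyset=\hat g$ and, for $S\ne\emptyset$,
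\begin{equation}\label{eq:system}
F_S(t,\eta)=\Phi_S(\eta+tk_S)-\sum_{\emptyset\ne R\subset S}\int_0^tV_R(t')\,s(k_R\cdot\eta')\,F_{S\setminus R}(t',\eta')\,dt',
\end{equation}
where
$$\eta'=\eta+(t-t')k_S,\qquad\rho_R(t)=F_R(t,0),\qquad V_R=\hat w(k_R)\rho_R.$$
This finite system is triangular. If the $F_R$ with $R\subsetneq S$ are known, then~\eqref{eq:system} at $\eta=0$ is a linear Volterra equation for $\rho_S$ with kernel $K_{k_S}$, and $\rho_S$ determines $F_S$. Hence there is a unique global continuous solution, and $F_S$ is linear in each $\phi_j$ with $j\in S$.

Iterating~\eqref{eq:system}, we obtain the finite sum
\begin{multline}\label{eq:finiteDyson}
F_S(\tau,\eta)=\sum_{m\ge0}(-1)^m\sum_{R_0,\dots,R_m}\int_{0<t_1<\dots<t_m<\tau}\Phi_{R_0}\big(\xi(0)\big)\times\\
\times\prod_{i=1}^ms\big(\ell_i\cdot\xi(t_i)\big)V_{R_i}(t_i)\,dt_i.
\end{multline}
Here $S$ is the disjoint union of $R_0,\dots,R_m$, with $|R_0|\le1$ and $R_i\ne\emptyset$ for $i\ge1$. The path is~\eqref{eq:path}, with $k_0=k_{R_0}$ and $\ell_i=k_{R_i}$.

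\begin{proposition}[Uniform bound at all orders]\label{prop:main}
There exists $B>0$ such that, for all $n\ge1$, all $k_1,\dots,k_n\in\R^d$, all $t\ge0$ and all $\eta$,
\begin{equation}\label{eq:allorders}
|F_{[n]}(t,\eta)|\le n!\,B^n\,e^{-2\lambda|\eta+tk_{[n]}|+\lambda|\eta|}\prod_{j=1}^n\|\phi_j\|.
\end{equation}
\end{proposition}

\subsection{Two lemmas on polygonal paths}

\begin{lemma}[Gain from concavity]\label{lem:path}
Let $\Lambda\in C^2([0,\tau])$ be concave, with $\Lambda(0)=0$ and $\Lambda(\tau)\ge0$. Every path~\eqref{eq:path} satisfies
\begin{multline*}
\int_0^\tau|\Lambda''(t)|\,|\xi(t)|\,dt+\frac{\Lambda(\tau)}\tau|\eta+\tau k|\\
\le\Lambda'(0)|\xi(0)|+\Big(\frac{\Lambda(\tau)}\tau-\Lambda'(\tau)\Big)|\eta|+\sum_i\Lambda(t_i)|\ell_i|.
\end{multline*}
\end{lemma}

\begin{proof}
Let $\bar\Lambda=\Lambda(\tau)/\tau$. By integration by parts, the integrals of $|\Lambda''|=-\Lambda''$ against $1-t/\tau$, $t/\tau$ and $G(t,t_i)$ are, respectively,
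$$\Lambda'(0)-\bar\Lambda,\qquad\bar\Lambda-\Lambda'(\tau),\qquad\Lambda(t_i)-t_i\bar\Lambda.$$
These three functions are non-negative, so~\eqref{eq:Green} gives
$$\int_0^\tau|\Lambda''|\,|\xi|\le\big(\Lambda'(0)-\bar\Lambda\big)|\xi(0)|+\big(\bar\Lambda-\Lambda'(\tau)\big)|\eta|+\sum_i\big(\Lambda(t_i)-t_i\bar\Lambda\big)|\ell_i|.$$
We add the inequality $\bar\Lambda|\eta+\tau k|\le\bar\Lambda|\xi(0)|+\bar\Lambda\sum_it_i|\ell_i|$, which follows from~\eqref{eq:xi0}.
\end{proof}

The path $\xi$ depends on its future, but $X(t)$ depends only on the corners before $t$. This is what the next lemma uses.

\begin{lemma}[Summation over the paths]\label{lem:jump}
Let $\pi_t$, $t\in[0,T]$, be a measurable family of non-negative measures on $\R^d$, whose total mass $a(t)$ is integrable. For $k_0\in\R^d$ and $M,N>0$, define $P^N_0=1$,
$$P_m^N:=\exp\Big(-M\int_0^{t_m}a(t)\big(N+|X(t)|\big)dt\Big)\prod_{i=1}^m\big(N+|X(t_i)|\big),$$
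and
$$I^N_m:=\int_{0<t_1<\dots<t_m<T}\int P^N_m\prod_{i=1}^m\pi_{t_i}(d\ell_i)\,dt_i.$$
Then $I^N_m\le M^{-m}$. If $k_0=0$ and $m\ge1$, then also $I^N_m\le NM^{1-m}\int_0^Ta$.
\end{lemma}

\begin{proof}
Fix the first $m-1$ corners, and set $t_0=0$. They determine the function $h(t)=a(t)(N+|X(t)|)$ on $[t_{m-1},t_m]$. Since $P^N_m$ does not depend on $\ell_m$, integrating over the last corner gives
$$P^N_{m-1}\int_{t_{m-1}}^Th(t_m)\exp\Big(-M\int_{t_{m-1}}^{t_m}h\Big)dt_m\le\frac{P^N_{m-1}}M.$$
Thus $I^N_m\le I^N_{m-1}/M$, with $I_0^N=1$. If $k_0=0$, then $X$ vanishes on $[0,t_1]$, and $I^N_1\le N\int_0^Ta$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

We first assume that $\epsilon:=\sum_j\|\phi_j\|\le\epsilon_*$. The constants $\epsilon_*\le1$ and $M\ge2$ will be chosen in Step 3.

\medskip\noindent\textbf{Step 1. Choice of the weight.}
Let $\Lambda$ be the maximal solution of the ordinary differential equation
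$$\Lambda''=-Ma,\qquad a(t):=\sum_{S\ne\emptyset}|k_S|\,|V_S(t)|\,e^{\Lambda(t)|k_S|},\qquad\Lambda(0)=0,\quad\Lambda'(0)=3\lambda.$$
The sum is finite and the $V_S$ are given continuous functions, so the solution exists at least as long as $\Lambda'\ge0$. Let $T>0$ be such that $\Lambda'\ge2\lambda$ on $[0,T]$, and put $A=\int_0^Ta$. Then
\begin{equation}\label{eq:boot}
MA\le\lambda,\qquad2\lambda\le\Lambda'(\tau)\le\frac{\Lambda(\tau)}\tau\le3\lambda\quad\text{for }0<\tau\le T.
\end{equation}
We will apply Lemma~\ref{lem:jump} to the measures
$$\pi_t=\sum_{S\ne\emptyset}p_S(t)\,\delta_{k_S},\qquad p_S(t):=|k_S|\,|V_S(t)|\,e^{\Lambda(t)|k_S|}.$$

\medskip\noindent\textbf{Step 2. Estimate of one path.}
Let $0<\tau\le T$ and
$$E(\tau,k,\eta):=\exp\Big(\frac{\Lambda(\tau)}\tau|\eta+\tau k|-\lambda|\eta|\Big).$$
Consider a path in~\eqref{eq:finiteDyson}, and let $N\ge1$ be the integer such that $N-1\le|\xi(0)|<N$. By~\eqref{eq:xi0} we have $N+|X|\le2N+|\xi|$. Lemma~\ref{lem:path} and~\eqref{eq:boot} then give
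$$M\int_0^\tau a\,(N+|X|)+\log E(\tau,k_S,\eta)\le5\lambda N+\sum_i\Lambda(t_i)|\ell_i|.$$
On the other hand,
$$|s(\ell_i\cdot\xi(t_i))|\le|\ell_i|\big(N+|X(t_i)|\big),\qquad|\Phi_{R_0}(\xi(0))|\le\|\Phi_{R_0}\|e^{\lambda_0}e^{-\lambda_0N}.$$
Recall that $\lambda_0\ge6\lambda$. Hence the integrand in~\eqref{eq:finiteDyson}, multiplied by $E(\tau,k_S,\eta)$, is bounded in modulus by
\begin{equation}\label{eq:onepath}
e^{\lambda_0}\|\Phi_{R_0}\|\sum_{N\ge1}e^{-\lambda N}\,\1\big(|\xi(0)|<N\big)\,P^N_m\prod_{i=1}^mp_{R_i}(t_i).
\end{equation}
For a fixed $N$, only the indicator function depends on $\tau$ and $\eta$.

We drop this indicator function and sum over all the $R_i$, disjoint or not. We have $\sum_{R_0}\|\Phi_{R_0}\|\le C_g+1$. By Lemma~\ref{lem:jump} and $M\ge2$, we find
\begin{equation}\label{eq:pointwise}
E(\tau,k_S,\eta)\,|F_S(\tau,\eta)|\le C_*:=2e^{\lambda_0}(C_g+1)\sum_{N\ge1}e^{-\lambda N}.
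\end{equation}

\medskip\noindent\textbf{Step 3. Control of the force.}
We now take $\eta=0$, so that $E=e^{\Lambda(\tau)|k_S|}$. For $S\ne\emptyset$ we have
$$\rho_S+K_{k_S}*\rho_S=\cN_S,$$
where $\cN_S$ is the sum of all the terms of~\eqref{eq:finiteDyson}, except the one with $R_0=\emptyset$ and $m=1$. In $\cN_S$, either $R_0$ is a singleton, or $k_0=0$ and $m\ge2$.

By~\eqref{eq:xi0}, $\xi(0)=\tau k_S-\sum_it_i\ell_i$. When the corners are fixed, we therefore have
$$\int_\R|k_S|\,\1\big(|\xi(0)|<N\big)\,d\tau\le2N.$$
We multiply~\eqref{eq:onepath} by $|k_S|$, integrate first in $\tau$, and then use the two bounds of Lemma~\ref{lem:jump}. The set $S$ is determined by $R_0,\dots,R_m$, so
\begin{align*}
&\sum_{S\ne\emptyset}\int_0^T|k_S|\,e^{\Lambda(\tau)|k_S|}|\cN_S(\tau)|\,d\tau\\
&\qquad\le e^{\lambda_0}\sum_{N\ge1}2Ne^{-\lambda N}\Big(\epsilon\sum_{m\ge0}M^{-m}+C_gNA\sum_{m\ge2}M^{1-m}\Big)\le C_1\Big(\epsilon+\frac AM\Big),
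\end{align*}
where $C_1$ does not depend on $M\ge2$.

Next, $\rho_S=\cN_S-r_{k_S}*\cN_S$ for $k_S\ne0$, and $\Lambda(\tau)\le\Lambda(t)+3\lambda(\tau-t)$ for $t\le\tau$. Lemma~\ref{lem:resolvent} gives
$$A\le C_2\Big(\epsilon+\frac AM\Big),\qquad C_2:=\max\big(1,W(1+C_0)C_1\big).$$
We choose $M=2C_2$ and $\epsilon_*=\min(1,\lambda/(2M^2))$. Since $A$ is finite, we obtain $A\le M\epsilon$. Therefore
$$\Lambda'\ge3\lambda-MA\ge5\lambda/2\qquad\text{on }[0,T].$$
By continuity, $\Lambda$ is global and $\Lambda'\ge2\lambda$ on $\R_+$. Hence~\eqref{eq:pointwise} holds for all times, and
\begin{equation}\label{eq:small}
|F_{[n]}(t,\eta)|\le C_*\,e^{-2\lambda|\eta+tk_{[n]}|+\lambda|\eta|}.
\end{equation}

\medskip\noindent\textbf{Step 4. Rescaling.}
For general non-zero $\phi_j$, we apply~\eqref{eq:small} to the functions $\epsilon_*\phi_j/(n\|\phi_j\|)$. By multilinearity, we obtain~\eqref{eq:allorders} with $C_*(n/\epsilon_*)^n$ in place of $n!\,B^n$. Since $n^n\le e^nn!$, we can take $B=e\max(1,C_*)/\epsilon_*$.\qed

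%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorem}\label{sec:proof}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal A_n(t,\eta;k_1,\dots,k_n)$ be the function $F_{[n]}$ of the previous section, for the choice $\phi_j=\phi_{k_j}$. It is Borel and symmetric in the frequencies, and every $F_S$ is equal to $\mathcal A_{|S|}$ evaluated at $(k_j)_{j\in S}$. We set $F^{(0)}=\hat g$ and
$$F^{(n)}(t,x,\eta):=\frac1{n!}\int e^{ik_{[n]}\cdot x}\mathcal A_n(t,\eta;k_1,\dots,k_n)\,\mu(dk_1)\cdots\mu(dk_n).$$
By Proposition~\ref{prop:main}, the measure of $F^{(n)}(t,\cdot,\eta)$ is dominated by
$$B^ne^{-2\lambda|\eta+tk|+\lambda|\eta|}\mu^{*n}(dk).$$
Thus $F:=\sum_nF^{(n)}$ converges and satisfies~\eqref{eq:majorant}, and $\nu(\R^d)\le2B\mu(\R^d)$. The potentials $V^{(n)}=w*F^{(n)}(t,\cdot,0)$, $n\ge1$, satisfy $\|V^{(n)}(t)\|_\gB\le W2^{-n}$. By dominated convergence, $V:=\sum_{n\ge1}V^{(n)}$ belongs to $C^0(\R_+,\gB)$.

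Let us check that $F=F_{\gamma^V}$. We insert $V=\sum_pV^{(p)}$ in~\eqref{eq:Dyson}. The resulting multiple series converges absolutely, because $|s|\le2/\hbar$. We group its terms by total degree, counting $0$ for $\hat g$, $1$ for $Q_0$ and $p$ for $V^{(p)}$. There are $n!/(n_0!\cdots n_m!)$ ordered partitions of $[n]$ into sets of sizes $n_0,\dots,n_m$. Hence, integrating~\eqref{eq:finiteDyson} with $S=[n]$ against $e^{ik_{[n]}\cdot x}\mu^{\otimes n}/n!$, we see that the terms of degree $n$ add up to $F^{(n)}$. So $F=F_{\gamma^V}$ and $V$ solves~\eqref{eq:fixed}. As explained in Section~\ref{sec:linear}, this gives the unique solution of~\eqref{eq:Hartree}.

We turn to the large time limit. Fix $k_1,\dots,k_n$ and $L$, and let $|\eta|\le L$. If $k_{[n]}\ne0$, then~\eqref{eq:allorders} gives
\begin{equation}\label{eq:tail1}
|\mathcal A_n(t,\eta)|\le n!\,B^ne^{3\lambda L}e^{-2\lambda t|k_{[n]}|}\underset{t\to\ii}\longrightarrow0.
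\end{equation}
If $k_{[n]}=0$, then $\eta'=\eta$ in~\eqref{eq:system}. Applying~\eqref{eq:allorders} to the subsets of $[n]$, we find
\begin{equation}\label{eq:tail2}
|\partial_t\mathcal A_n(t,\eta)|\le C_{n,L}\,|\eta|\sum_{\emptyset\ne R\subset[n]}|k_R|\,e^{-2\lambda t|k_R|}.
\end{equation}
The right side is integrable in time. So $\mathcal A_n(t,\eta)$ converges, uniformly for $|\eta|\le L$, to a limit $\mathcal A_n(\ii,\eta)$ which is bounded by $n!\,B^ne^{-\lambda|\eta|}$. We define
$$\hat g_\ii(\eta):=\hat g(\eta)+\sum_{n\ge1}\frac1{n!}\int_{k_{[n]}=0}\mathcal A_n(\ii,\eta)\,d\mu^{\otimes n}.$$
This function satisfies the stated bound. Since $|\mathcal A_n|\le n!\,B^ne^{\lambda L}$ in all cases,~\eqref{eq:limit} follows by dominated convergence. The norm $\|\gamma(t)\|$ is constant, so the local uniform convergence of the kernels implies the weak convergence of the operators.

Finally,~\eqref{eq:tail2} at $\eta=0$ shows that the zero frequency part of the density does not depend on time. This gives~\eqref{eq:density}. The estimate on $\nabla V$ follows by integrating $W|k|e^{-2\lambda t|k|}\nu(dk)$ in time.
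\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rates}]
We estimate the integral in~\eqref{eq:density}. In case (i), $\nu$ is carried by the same lattice as $\mu$. In case (ii), the subadditivity of $|\cdot|_\Gamma$ gives $\int e^{\delta|k|_\Gamma}\nu(dk)\le1$, and~\eqref{eq:Dioph} gives $2\lambda t|k|+\delta|k|_\Gamma\ge ct^{1/(1+\beta)}$ for $k\ne0$. In case (iii), a ball of radius $r$ has $\mu^{*n}$-measure at most $Cr^\alpha\mu(\R^d)^{n-1}$, hence $\nu$-measure at most $2BCr^\alpha$.

Since $\hat w(0)=0$, the same bounds hold for $\|V(t)\|_{L^\ii}$. When they are integrable, $e^{-i\hbar t\Delta/2}U_V(t)$ converges in norm, by Duhamel's formula.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classical}]
The condition~\eqref{eq:Penrose} passes to the limit $\hbar=0$. So Proposition~\ref{prop:main} applies for all $\hbar\in[0,1]$ with the same constants, and the series $\sum_nF^{(n)}$ defines $F$ for $\hbar=0$. The proofs of~\eqref{eq:majorant}--\eqref{eq:density} are unchanged.

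For fixed frequencies, an induction on $|S|$ in~\eqref{eq:system} shows that $\mathcal A_n$ is continuous in $\hbar\in[0,1]$, locally uniformly in $(t,\eta)$. By~\eqref{eq:tail1} and~\eqref{eq:tail2}, whose constants do not depend on $\hbar$, the continuity is uniform in $t\ge0$. Dominated convergence gives the convergence of $F_{\gamma(t)}$. It also gives that of $\nabla V(t)$ in $L^\ii$ for $t>0$, and~\eqref{eq:majorant} bounds $\nabla^2V(t)$ by $C/t^2$. We can thus pass to the limit in the equation
$$\partial_tF+i\nabla_x\cdot\nabla_\eta F=\frac{V(x-\hbar\eta/2)-V(x+\hbar\eta/2)}{i\hbar}\,F,$$
which is~\eqref{eq:Hartree} written for $F=F_\gamma$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finite regularity}\label{sec:finite}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $\hbar=1$, and we use the quantum bound $|s|\le2$. For a lattice, this bound removes the echoes altogether. For a Diophantine group it costs one small divisor at each corner, which would normally lead to a loss of derivatives. The next lemma shows that the divisor of any given corner can be charged to the other corners.

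For a path~\eqref{eq:path} with $\eta=0$, $k_0\in\Gamma$ and $\ell_i\in\Gamma\setminus\{0\}$, we set
$$y_0=1+|k_0|_\Gamma+|\xi(0)|,\qquad y_i=1+|\ell_i|_\Gamma+t_i|\ell_i|,\quad i=1,\dots,m.$$

\begin{lemma}\label{lem:divisor}
In case {\rm(b)}, for every $j\in\{1,\dots,m\}$ we have
$$|s(\ell_j\cdot\xi(t_j))|\le C|\ell_j|\,Y^\beta,\qquad\text{where}\quad Y:=\sum_{0\le i\le m,\ i\ne j}y_i.$$
\end{lemma}

\begin{proof}
Let $p=k_0+\ell_1+\dots+\ell_{j-1}\in\Gamma$, so that $|p|_\Gamma\le Y$. From~\eqref{eq:xi0} and~\eqref{eq:Green} we get
$$|\xi(t_j)+t_jp|=\Big|\xi(0)+\sum_{i<j}t_i\ell_i\Big|\le Y,\qquad|\xi(t_j)|\le Y+t_j|\ell_j|.$$
Therefore $t_j|p|\le2Y+t_j|\ell_j|$. If $p=0$ or $|p|\ge2|\ell_j|$, it follows that $t_j|p|\le4Y$. Then $|\xi(t_j)|\le5Y$, and we use $|s(a)|\le|a|$ and $\beta\ge1$. Otherwise $0<|p|<2|\ell_j|$, and~\eqref{eq:Dioph} gives $|s|\le2\le4|\ell_j|/|p|\le C|\ell_j|Y^\beta$.
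\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $\cX$ be the Banach space of the families $(V_k(t))_{k\in\Gamma\setminus\{0\}}$ for which the left side of~\eqref{eq:finite} is finite. In both cases (a) and (b) we have
\begin{equation}\label{eq:L1}
\sum_k\int_0^\ii|V_k(t)|\,dt\le C\|V\|_\cX.
\end{equation}
Denote by $D_m(V_1,\dots,V_m;Q)$ the non-zero frequencies of the $m$-th term of~\eqref{eq:Dyson} at $\eta=0$, with the initial datum $Q$ and with the potential $V_i$ at the time $t_i$. We claim that
\begin{equation}\label{eq:multilinear}
\|D_m(V_1,\dots,V_m;Q)\|_\cX\le C^{m+1}\|Q\|_{\Gamma,q}\prod_{i=1}^m\|V_i\|_\cX.
\end{equation}

We first prove that
\begin{equation}\label{eq:tame}
(1+|k|_\Gamma+\tau|k|)^\sigma\prod_{i=1}^m|s(\ell_i\cdot\xi(t_i))|\le C^m\,y_0^\sigma\prod_{i=1}^m|\ell_i|\,y_i^\sigma.
\end{equation}
In case (a) this is clear, since $\sigma=0$ and $|s|\le2\le C|\ell_i|$. In case (b), let $y_j$ be the largest of $y_0,\dots,y_m$. By~\eqref{eq:xi0}, $1+|k|_\Gamma+\tau|k|\le(m+1)y_j$. At the corners $i\ne j$ we use $|s|\le2\le C|\ell_i|y_i^\beta$. At the corner $j$, if $j\ge1$, we use Lemma~\ref{lem:divisor} together with $Y\le m\prod_{i\ne j}y_i$. The left side of~\eqref{eq:tame} is then at most
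$$C^m(m+1)^{\sigma+\beta}\,y_j^\sigma\prod_{i\ne j}y_i^{2\beta}\prod_{i=1}^m|\ell_i|.$$
This proves~\eqref{eq:tame}, because $\sigma\ge2\beta$.

Next, $y_0^\sigma|\phi_{k_0}(\xi(0))|\le c_{k_0}(1+|\xi(0)|)^{\sigma-q}$, where $\sum_{k_0}c_{k_0}=\|Q\|_{\Gamma,q}$. Since $\xi(0)=\tau k-\sum_it_i\ell_i$ and $q-\sigma>1$, we have
$$\int_\R|k|\,(1+|\xi(0)|)^{\sigma-q}\,d\tau\le\frac2{q-\sigma-1}.$$
Integrating first in $\tau$ and then over the corners, we obtain~\eqref{eq:multilinear}.

After inversion of the linear response, the equation~\eqref{eq:fixed} reads
$$V_k=\hat w(k)\,(\delta_0-r_k)*\Big(\sum_{m\ge0}D_m(V,\dots,V;Q_0)+\sum_{m\ge2}D_m(V,\dots,V;\gamma_g)\Big)_k.$$
The convolution with $r_k$ is bounded on $\cX$, by Lemma~\ref{lem:resolvent}. By~\eqref{eq:multilinear}, the right side is a contraction on a ball of $\cX$ of radius $C\|Q_0\|_{\Gamma,q}$, provided that $\epsilon_0$ is small enough. Its fixed point $V$ satisfies~\eqref{eq:finite}, and $V\in L^1(\R_+,\gB)$ by~\eqref{eq:L1}.

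Write $F_{\gamma^V(t)}=\sum_ke^{ik\cdot x}H_k(t,\eta+tk)$. Let $C_0(\R^d)$ be the space of continuous functions vanishing at infinity. By~\eqref{eq:rules}, $H$ solves a linear integral equation in $\ell^1(\Gamma,C_0(\R^d))$, whose generator has norm at most $2\|V(t)\|_\gB$. Hence $H(t)$ is continuous in this space and has a limit $H(\ii)$ as $t\to\ii$. In particular $V\in C^0(\R_+,\gB)$, so that $V$ is real and defines the unique solution.

For $k\ne0$, $H_k(\ii,\eta+tk)$ tends to $0$ locally uniformly in $\eta$. This proves~\eqref{eq:limit} with $\hat g_\ii=H_0(\ii,\cdot)$. The function $g_\ii$ is bounded, because $g_\ii(-i\nabla)$ is the weak limit of the bounded family $\gamma(t)$. Scattering follows from $V\in L^1_tL^\ii_x$, as in Corollary~\ref{cor:rates}.
\end{proof}

\end{document}
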